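\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{Ass}[thm]{Assumption}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}

\begin{document}

\title[Lavrentiev phenomenon for quasiconvex functionals]{Lavrentiev phenomenon for quasiconvex functionals in every range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no restriction on the exponents $1<p<q$ excludes the Lavrentiev phenomenon for autonomous vectorial functionals with $(p,q)$-growth. In all dimensions $m,d\ge 2$ we construct a smooth quasiconvex integrand for which the gap appears with linear boundary data. The functional is not weakly lower semicontinuous, and for $d\geq 3$ it has no minimizer. For every $p>3$ we also give a frame-indifferent example in three-dimensional elasticity. Hence Ball's existence theorem, with a body force potential, does not extend from polyconvex to quasiconvex stored energies. The estimate behind this example also proves Kinderlehrer's conjecture on two incompatible wells in dimension three. Finally, for all $3\le p<q$ we obtain a gap for a polyconvex integrand.
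\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\noindent This paper is about autonomous functionals
\begin{equation}\label{eq:functional}
\W(u,\Omega):=\int_\Omega W(\nabla u(x))\diff x .
\end{equation}
The map $u$ is defined on a bounded Lipschitz domain $\Omega\subset\R^d$ and takes values in $\R^m$, while the integrand $W\geq 0$ satisfies
\begin{equation}\label{eq:growth}
c\,|F|^p-C\le W(F)\le C\,(1+|F|^q),\qquad 1<p<q<\infty .
\end{equation}
A typical case is $W(F)=|F|^p+a(F)\,|F|^q$ with bounded $a\ge0$. This is a double phase integrand whose phase is selected by the gradient instead of the position.

The Lavrentiev phenomenon is the strict inequality
\begin{equation}\label{eq:gap}
\inf_{u\in u_0+W^{1,p}_0(\Omega)}\W(u,\Omega)<\inf_{u\in u_0+W^{1,q}_0(\Omega)}\W(u,\Omega).
\end{equation}
For the usual double phase integrand $|F|^p+a(x)|F|^q$ with $a\in C^\alpha$, Bul\'{\i}\v{c}ek, Gwiazda and Skrzeczkowski \cite{BGS} excluded it when $q\le p+\alpha\max(1,\frac pd)$, for scalar and for vector-valued maps. H\"ast\"o and Ok \cite{HO} recently reached $q\le p+\alpha\max(1,\frac{p-1}{d-1})$, which is optimal by \cite{BDS}. So the phenomenon disappears once $q$ is close to $p$, and one may expect the same for \eqref{eq:functional}. For convex $W$ this is supported by Jensen's inequality, see \cite{KRS}. The natural assumption for vectorial problems, however, is Morrey's quasiconvexity \cite{Morrey}. When $p=q$, it gives weak lower semicontinuity and existence of minimizers.

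We prove that for quasiconvex integrands there is no admissible range of exponents at all. For all $m,d\ge2$ and all $1<p<q$, inequality \eqref{eq:gap} can hold with linear $u_0$, weak lower semicontinuity can fail and, for $d\ge3$, minimizers need not exist. We also construct a frame-indifferent example in three-dimensional elasticity and a polyconvex example.

Let us place these results in the literature. For linear $u_0$, excluding \eqref{eq:gap} amounts to proving that a quasiconvex $W$ is $W^{1,p}$-quasiconvex in the sense of Ball and Murat \cite{BM}. They showed that this fails for $|F|^p+\Lambda|\det F|$ with $p<d$ and large $\Lambda$, because of cavitation. Related effects below the dimension come from weakly quasiregular maps, see \cite{YZ}. The competitors in these examples are discontinuous, and we know of no earlier finite-valued example with $p\ge d$. The theory under \eqref{eq:growth} has either assumed $W^{1,p}$-quasiconvexity \cite{Schmidt}, or replaced \eqref{eq:functional} by its relaxation from $W^{1,q}$ \cite{Marcellini,FM}. Our examples show that no condition on $p$ and $q$ can make these precautions unnecessary.

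Next, we turn to elasticity. Ball's existence theorem \cite{Ball77} assumes polyconvexity, and Problem~1 in \cite{Ball02} asks for an existence theory for quasiconvex stored energies that blow up as $\det F\to0^+$. It is also asked in \cite{BMi,Ball02} whether the Lavrentiev phenomenon can occur when all deformations of finite energy are continuous. The known examples of this kind rely on a singularity at a corner of the boundary \cite{FHM}, or on a self-intersection of a body with partly free boundary \cite{AKM}. See also \cite{BHMR} for the neo-Hookean model. In our example the domain is arbitrary, the boundary datum is $\lambda x$, and one can arrange that all deformations of finite energy are homeomorphisms.

Finally, we describe the main ideas. The competitors are staircase laminates, a tool due to Faraco \cite{Faraco}, see also \cite{CFM}. The difficulty is to show that a staircase cannot be stopped after finitely many steps at a bounded cost. We achieve this by choosing staircases in which every step is incompatible with all the previous ones. This yields an inequality of Korn type in $W^{1,q}$, or mean coercivity in the language of \cite{YZ}, from which the integrand is built. In the plane we use an expanding version of Tartar's square \cite{Tartar}, and we detect the incompatibility with a function of \v{S}ver\'ak \cite{Sverak}. In elasticity each step is a whole well $SO(3)A$ and a new estimate is needed. We observe that Saint-Venant's compatibility condition turns $|\nabla u-I|^2$ into an adjoint solution of a uniformly elliptic equation. Such solutions satisfy doubling and reverse H\"older inequalities \cite{FS}, and we combine these with geometric rigidity \cite{FJM}. For other uses of nonlinear elliptic estimates for constrained fields, see \cite{GRS}.

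The same estimate proves Kinderlehrer's conjecture \cite{Kinderlehrer} that two wells in $\R^{3\times3}$ without rank-one connections support no microstructure. To our knowledge, this was known only under additional conditions on the wells, see \cite{Matos,DKMS}.

The paper is organized as follows. Section~\ref{sect:main} contains the statements. In Section~\ref{sect:stairs} we reduce the construction to one abstract assumption. We verify it in the plane in Section~\ref{sect:plane} and in elasticity in Section~\ref{sect:elasticity}. Section~\ref{sect:poly} treats polyconvex integrands. The appendix lists the results we quote and contains the proof of the two-well theorem.

\section{Main results}\label{sect:main}

We begin with notation. We write $|F|$ for the Euclidean norm of a matrix, $\sym F=\frac12(F+F^T)$ and $\langle F\rangle=(1+|F|^2)^{1/2}$. Balls are denoted by $B_r(x)$, with $B_r=B_r(0)$, and $4B$ is the ball concentric with $B$ and four times larger. The target space is omitted from the notation for function spaces. A function $W$ is \emph{quasiconvex} if $\int_{B_1} W(F+\nabla\varphi)\diff x\ge |B_1|\,W(F)$ for all $F$ and all $\varphi\in C_c^\infty(B_1)$. It is \emph{polyconvex} if it is a convex function of the minors of $F$, and \emph{frame-indifferent} if $W(QF)=W(F)$ for all rotations $Q$.

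Given $W$ and a matrix $F_0$, we let $u_0(x)=F_0x$. We consider the following properties, each required to hold for every bounded Lipschitz domain $\Omega$.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} (Lavrentiev phenomenon) We have
$$
\inf_{u_0+W^{1,p}_0(\Omega)}\W<\inf_{u_0+W^{1,q}_0(\Omega)}\W=\inf_{u_0+C_c^\infty(\Omega)}\W=\W(u_0,\Omega).
$$
\item\label{L2} (no lower semicontinuity) There are $u^n\in u_0+W_0^{1,p}(\Omega)$ with $u^n\rightharpoonup u_0$ in $W^{1,p}(\Omega)$ and $\limsup_n\W(u^n,\Omega)<\W(u_0,\Omega)$.
\item\label{L3} (no minimizer) The functional $\W(u,\Omega)+\int_\Omega|u-u_0|^p\diff x$ does not attain its infimum on $u_0+W^{1,p}_0(\Omega)$.
\end{enumerate}

\begin{thm}\label{thm:main}
Let $m,d\ge2$ and $1<p<q<\infty$. There are a smooth quasiconvex function $W:\R^{m\times d}\to[0,\infty)$ satisfying \eqref{eq:growth} and a matrix $F_0$ such that \ref{L1}--\ref{L3} hold. If $d\ge3$, then $\W$ itself has no minimizer in $u_0+W^{1,p}_0(\Omega)$.
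\end{thm}

The restriction on the dimensions is necessary. If $m=1$ or $d=1$, quasiconvex functions are convex and $u_0$ is a minimizer by Jensen's inequality.

In elasticity we start from a standard stored energy and modify it only at large strains.

\begin{Ass}\label{ass:W0}
The function $W_0:\R^{3\times3}\to[0,\infty]$ is continuous, polyconvex and frame-indifferent, and $W_0(F)=\infty$ for $\det F\le0$. For some $3<p\le r<\infty$,
$$
c\,|F|^p-C\le W_0(F)\le C\left(|F|^r+(\det F)^{-r}\right)\qquad\mbox{whenever }\det F>0 .
$$
\end{Ass}

\begin{thm}\label{thm:elasticity}
Let $W_0$ satisfy Assumption~\ref{ass:W0} and let $R>0$. There are $q>p$, $\lambda>0$ and a smooth, frame-indifferent, quasiconvex function $V:\R^{3\times3}\to\R$ with
$$
0\le V(F)\le C\,(1+|F|^q),\qquad V(F)=0\ \mbox{ for }|F|\le R,
$$
such that \ref{L1}--\ref{L3} hold for the quasiconvex stored energy $W=W_0+V$ and $F_0=\lambda I$.
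\end{thm}

One may take $W_0(F)=|F|^p+(\det F)^{-s}$ with any $p>3$ and $s>0$. If $\frac6p+\frac2s<1$, all competitors of finite energy are homeomorphisms by \cite{Ball81}. We point out the limits of Theorem~\ref{thm:elasticity}. The function $V$ is not claimed to be isotropic, the exponent $q$ is large, and nonexistence is obtained only in the presence of the body force potential in \ref{L3}.

For polyconvex integrands with $p\ge d$ there is no gap with linear data. There is one with smooth data.

\begin{thm}\label{thm:poly}
Let $3\le p<q<\infty$ and $\Omega=B_1\subset\R^3$. There are a polyconvex function $H:\R^{36\times3}\to[0,\infty)$, positively homogeneous of degree $q$, and $u_0\in C^\infty(\overline\Omega)$ such that \eqref{eq:gap} holds for $W(F)=|F|^p+H(F)$.
\end{thm}

The last result is a by-product of the proof of Theorem~\ref{thm:elasticity}.

\begin{thm}\label{thm:wells}
Let $K=SO(3)A\cup SO(3)A'$ with $\det A,\det A'>0$, and suppose that no two elements of $K$ differ by a matrix of rank one. If $u_k\in W^{1,2}(\Omega)$ and $\dist(\nabla u_k,K)\to0$ in $L^2(\Omega)$, then a subsequence of $\nabla u_k$ converges in $L^2(\Omega)$ to a constant matrix.
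\end{thm}

\section{Staircases and quasiconvex envelopes}\label{sect:stairs}

\begin{Def}\label{def:stairs}
A staircase with parameters $\theta\in(0,1)$ and $L>1$ is a sequence of pairs of matrices $(P_j,A_j)_{j\ge0}$ such that
$$
P_j=(1-\theta)A_j+\theta P_{j+1},\qquad \operatorname{rank}(P_{j+1}-A_j)=1,\qquad |P_j|+|A_j|\le C L^j .
$$
\end{Def}

The first lemma is the usual realization of a laminate by a Sobolev map. It uses the following standard observation, cf.~\cite{BM}. Let $D,D'$ be bounded open sets with $|\partial D|=0$, and let $\varphi\in W^{1,p}_0(D)$. By Vitali's theorem, almost all of $D'$ is covered by disjoint sets $x_i+r_iD\subset D'$ with $r_i\le r$. The maps $r_i\varphi((x-x_i)/r_i)$ define an element of $W^{1,p}_0(D')$ whose $L^p$ norm is $O(r)$ and whose gradient has the same normalized distribution as $\nabla\varphi$. In particular, the number
\begin{equation}\label{eq:mean_inf}
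\mathfrak m(W,F_0):=\inf_{\varphi\in W_0^{1,p}(D)}\frac1{|D|}\int_DW(F_0+\nabla\varphi)\diff x
\end{equation}
is the same for all bounded open sets $D\neq\emptyset$ with $|\partial D|=0$.

\begin{lem}\label{lem:realization}
Let $(P_j,A_j)$ be a staircase with $\theta L^p<1$, and let $F_0=P_0$. Let $W$ be continuous with values in $[0,\infty]$, finite on every segment $[A_j,P_{j+1}]$, and such that $W(F)\ge c|F|^p-C$. Suppose that $u_0$ minimizes $\W$ on $u_0+W^{1,q}_0(\Omega)$ for every $\Omega$ and that
\begin{equation}\label{eq:jensen_fails}
e:=(1-\theta)\sum_{j\ge0}\theta^j\,W(A_j)<W(P_0).
\end{equation}
Then \ref{L1}--\ref{L3} hold.
\end{lem}
\begin{proof}
Fix $\varepsilon\in(0,1)$. Starting from $u_0$ and $D_0=\Omega$, we construct Lipschitz maps $u_j$ and decreasing open sets $D_j$ with $\nabla u_j=P_j$ on $D_j$ and $|D_j|\le\theta^j|\Omega|$. Write $P_{j+1}-A_j=a\otimes n$. Let $\sigma$ be a $1$-periodic Lipschitz function with $\sigma'=1-\theta$ on $(0,\theta)$ and $\sigma'=-\theta$ on $(\theta,1)$. Take an open set $O\Subset D_j$ and $\zeta\in C_c^\infty(D_j;[0,1])$ with $\zeta=1$ on $O$, and put
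$$
u_{j+1}(x)=u_j(x)+\ell^{-1}\zeta(x)\,\sigma(\ell\,x\cdot n)\,a .
$$
On $D_j$, the gradient $\nabla u_{j+1}$ lies within $O(1/\ell)$ of $[A_j,P_{j+1}]$. Up to a null set, $O$ splits into two open sets on which $\nabla u_{j+1}$ equals $A_j$ and $P_{j+1}$ respectively. Their proportions tend to $1-\theta$ and $\theta$ as $\ell\to\infty$. Let $D_{j+1}$ be the second one. Choosing first $|D_j\setminus O|$ small and then $\ell$ large, we get $|D_{j+1}|\le\theta|D_j|$, $\|u_{j+1}-u_j\|_\infty\le\varepsilon2^{-j}$ and
$$
\int_{D_j\setminus D_{j+1}}W(\nabla u_{j+1})\diff x\le(1-\theta)\,\theta^j\,W(A_j)\,|\Omega|+\varepsilon2^{-j}.
$$
As $\theta^j|P_j|^p$ is bounded, $(u_j)$ is bounded in $W^{1,p}(\Omega)$. Its limit $u$ belongs to $u_0+W_0^{1,p}(\Omega)$ and equals $u_j$ outside $D_j$. Therefore
$$
\W(u,\Omega)\le e\,|\Omega|+2\varepsilon,\qquad\|u-u_0\|_\infty\le2\varepsilon .
$$
Letting $\varepsilon\to0$ we obtain \ref{L1} and \ref{L2}. By the covering argument above, the infimum in \ref{L3} equals $\mathfrak m(W,F_0)|\Omega|$. A minimizer would therefore be equal to $u_0$ and would minimize $\W$, contrary to \ref{L1}.
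\end{proof}

It remains to find quasiconvex functions satisfying \eqref{eq:jensen_fails}. They come from the following assumption.

\begin{Ass}\label{ass:abstract}
The function $f:\R^{n\times n}\to\R$ and the staircase $(P_j,A_j)$ satisfy:
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} (growth) $f(0)=0$ and $|f(F)-f(G)|\le C(|F|+|G|)^{q-1}|F-G|$,
\item\label{A2} (integral inequality) $\int_{\R^n}f(\nabla v)\diff x\ge0$ for all $v\in C_c^\infty(\R^n)$,
\item\label{A3} (negativity on the steps) $f(A_j)\le-c\,L^{jq}$ for some $c>0$ and all $j\ge0$,
\item\label{A4} (exponents) $\theta L^p<1<\theta L^q$.
\end{enumerate}
\end{Ass}

\begin{lem}\label{lem:envelope}
Let Assumption~\ref{ass:abstract} hold and let $R>0$. There is a smooth quasiconvex function $V$ with $0\le V(F)\le C(1+|F|^q)$ which vanishes on $\{|F|\le R\}$ and at every $A_j$, while $V(P_k)>0$ for all large $k$. If $f$ is frame-indifferent, so is $V$.
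\end{lem}
\begin{proof}
For $M>0$, let $G_M$ be the quasiconvex envelope of $\max(f,-M)$, see Theorem~\ref{thm:quoted}~\ref{Q:envelope}. It is rank-one convex, $G_M\le\max(f,-M)\le f^+$, and $G_M(0)=0$ by \ref{A2}. Convexity in each column gives
$$
0=G_M(0)\le2^{-n}\sum G_M\big(P_0\diag(\pm1,\dots,\pm1)\big),
$$
where the sum runs over all choices of signs. Hence $G_M(P_0)\ge-C_1$ with $C_1$ independent of $M$. Along the staircase we obtain
$$
-C_1\le(1-\theta)\sum_{j<k}\theta^j\max(f(A_j),-M)+\theta^k\,G_M(P_k).
$$
By \ref{A3} and \ref{A4}, $\sum_j\theta^jf(A_j)=-\infty$. So we can fix $k$ and then $M$ such that $G_M(P_k)>0$. Since $G_M(A_j)\le0$, we have $G_M(P_{j+1})\ge G_M(P_j)/\theta$, and therefore $G_M(P_j)\to\infty$.

By \ref{A1} and \ref{A3}, there is $\varepsilon\in(0,1)$ such that $f\le0$ in the $\varepsilon$-neighbourhood of every $A_j$. Let $T=\max_{|F|\le R+1}f^+(F)$ and let $\eta_\varepsilon$ be the standard radial mollifier on $\R^{n\times n}$. Maxima and averages of translates preserve quasiconvexity, so $V=\eta_\varepsilon*(G_M-T)^+$ has the required properties. All these operations also preserve frame-indifference.
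\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sect:plane}

\subsection{Inequalities for Hessians}
We obtain \ref{A2} from inequalities for scalar functions. For a symmetric $n\times n$ matrix $S$ let
$$
h(S):=\begin{cases}0&\mbox{if $I-S$ is positive definite},\\-\det(I-S)&\mbox{otherwise}.\end{cases}
$$
This function is continuous, and
\begin{equation}\label{eq:h_bounds}
h(S)=0\ \mbox{ for }|S|<1,\qquad|h(S)-h(S')|\le C(|S|+|S'|)^{n-1}|S-S'| .
\end{equation}
The next lemma is a special case of a theorem of \v{S}ver\'ak \cite{Sverak}.

\begin{lem}\label{lem:sverak}
For every scalar $\phi\in C_c^\infty(\R^n)$ we have $\int_{\R^n}h(\nabla^2\phi)\diff x\ge0$.
\end{lem}
\begin{proof}
Let $B$ be a ball containing the support of $\phi$, and let $y\in B$. At a global minimum point $x$ of $\frac12|x|^2-\phi(x)-y\cdot x$ we have $x-\nabla\phi(x)=y$ and $\nabla^2\phi(x)\le I$. The first relation forces $x\in B$. By the area formula,
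$$
|B|\le\int_{B\cap\{\nabla^2\phi\le I\}}\det(I-\nabla^2\phi)\diff x .
$$
It remains to subtract the identity $|B|=\int_B\det(I-\nabla^2\phi)\diff x$.
\end{proof}

\begin{lem}\label{lem:transfer}
Let $g$ satisfy \ref{A1} on symmetric matrices, and let $\int g(\nabla^2\phi)\diff x\ge0$ for all $\phi\in C_c^\infty(\R^n)$. For every $\varepsilon>0$ there is $C_\varepsilon$ such that
$$
g_\varepsilon(F):=g(\sym F)+\varepsilon|F|^q+C_\varepsilon|F-F^T|^q
$$
satisfies \ref{A1} and \ref{A2}.
\end{lem}
\begin{proof}
Only \ref{A2} needs a proof. Let $v\in C_c^\infty(\R^n)$ and let $\phi$ be the Newtonian potential of $\dv v$. Then $|\nabla^k\phi|\le C|x|^{1-n-k}$ at infinity. Cutting $\phi$ off, we see that $\int g(\nabla^2\phi)\diff x\ge0$. Moreover,
$$
\partial_jv_i-\partial_i\partial_j\phi=\sum_k\partial_j\partial_k\Delta^{-1}(\partial_kv_i-\partial_iv_k),
$$
so $\|\nabla v-\nabla^2\phi\|_q\le C\|\nabla v-\nabla v^T\|_q$ by the Calder\'on--Zygmund inequality. By \ref{A1} and H\"older's inequality,
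$$
\int g(\sym\nabla v)\diff x\ge-C\,\|\nabla v\|_q^{q-1}\,\|\nabla v-\nabla v^T\|_q ,
$$
and we conclude with Young's inequality.
\end{proof}

\subsection{Staircases in the plane}

\begin{lem}\label{lem:plane}
For $n=2$ and all $1<p<q<\infty$, there are $f$ and a staircase satisfying Assumption~\ref{ass:abstract}.
\end{lem}
\begin{proof}
\noindent\underline{\textbf{Case 1: $q>2$.}} Define
$$
JF:=\begin{pmatrix}0&-1\\1&0\end{pmatrix}F\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$
Then $J$ preserves norm and rank, $J^4$ is the identity and $J\diag(x,y)=\diag(-y,x)$. Fix $L\geq2$ with $L^{q-2}\ge25$ and $L^{q-p}>25$, and set $\delta=25L^{2-q}\le1$. For $j\in\Z$ let
$$
P_j=L^jJ^j\diag(1,L),\qquad A_j=L^jJ^j\diag(1+\delta,L),\qquad\theta=\frac{\delta}{1+\delta+L^2}.
$$
Since $P_1=\diag(-L^2,L)$, the terms with $j\ge0$ form a staircase. We have $\frac{25}2\le\theta L^q\le25$, which gives \ref{A4}.

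We now evaluate $h$ on this spiral. As $A_{-1}=\diag(1,-(1+\delta)/L)$ and $|A_j|<1$ for $j\le-2$, we have $h(A_j)=0$ for $j<0$. Further, $h(A_0)=-\delta(L-1)$, and $|h(A_j)|\le6L^{2j+1}$ for $j\ge1$. Therefore
\begin{equation}\label{eq:negative_sum}
s:=\sum_{j\in\Z}L^{-jq}h(A_j)\le-\tfrac{25}2L^{3-q}+12L^{3-q}<0 .
\end{equation}
Let $g(S)=\sum_{j\in\Z}L^{-4jq}h(L^{4j}S)$. By \eqref{eq:h_bounds} and $q>2$, the series of absolute values is bounded by $C|S|^q$ and $g$ satisfies \ref{A1}. Lemma~\ref{lem:sverak} gives $\int g(\nabla^2\phi)\diff x\ge0$. With $g_\varepsilon$ from Lemma~\ref{lem:transfer}, put
$$
f(F)=\sum_{k=0}^3L^{-kq}\,g_\varepsilon(L^kJ^kF).
$$
The map $J$ corresponds to orthogonal changes of variables in the domain and in the target, so $f$ satisfies \ref{A1} and \ref{A2}. Finally, $f(A_j)=L^{jq}(s+4\varepsilon|A_0|^q)$. By \eqref{eq:negative_sum}, this gives \ref{A3} for small $\varepsilon$.\\

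\noindent\underline{\textbf{Case 2: $q\le2$.}} Here a staircase of the type used in \cite{Faraco} suffices. By Theorem~\ref{thm:quoted}~\ref{Q:NV}, Lemma~\ref{lem:transfer} applies to
$$
g(S)=|S_{11}+S_{22}|^q-(q-1)^q\,|S_{11}-S_{22}|^q .
$$
Fix $\kappa\in(\frac2q,\frac2p)$, and let $J$ now exchange the two entries of a diagonal matrix. Then
$$
P_j=L^jJ^j\diag(1,L),\qquad A_j=L^jJ^j\diag(1-\kappa,L),\qquad\theta=\frac\kappa{\kappa+L^2-1}
$$
is a staircase. As $L\downarrow1$,
$$
\frac{\log\theta}{\log L}\to-\frac2\kappa\in(-q,-p),\qquad g(A_0)\to(2-\kappa)^q-(q-1)^q\kappa^q<0 .
$$
Moreover, $g_\varepsilon(A_j)=L^{jq}(g(A_0)+\varepsilon|A_0|^q)$. We take $L$ close to $1$ and $f=g_\varepsilon$ with small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V:\R^{2\times2}\to\R$ be given by Lemmas~\ref{lem:plane} and~\ref{lem:envelope}, and fix $k$ with $V(P_k)>0$. Set $W_2(F)=\langle F\rangle^p+\Lambda V(F)$. The sum $\sum_j\theta^jW_2(A_{k+j})$ is finite and does not depend on $\Lambda$. So, for large $\Lambda$, \eqref{eq:jensen_fails} holds for $W_2$ and the staircase $(P_{k+j},A_{k+j})_{j\ge0}$.

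For $F\in\R^{m\times d}$, let $F'$ be its upper left $2\times2$ block and let $F''$ collect the other entries. Define
$$
W(F)=W_2(F')+\langle F''\rangle^p-1 .
$$
This function is smooth, satisfies \eqref{eq:growth}, and is quasiconvex by Fubini's theorem. By the upper bound in \eqref{eq:growth} and density, linear maps minimize $\W$ under perturbations in $W_0^{1,q}(\Omega)$. We complete the matrices of the staircase with zeros. Then Lemma~\ref{lem:realization} gives \ref{L1}--\ref{L3} with $F_0=P_k$.

Now let $d\ge3$, write $x=(y,z)\in\R^2\times\R^{d-2}$ and put $\mathfrak m_2=\mathfrak m(W_2,P_k)$. Let $u\in u_0+W^{1,p}_0(\Omega)$. For a.e.\ $z$, the slice $\Omega_z\subset\R^2$ has null boundary and $(u-u_0)(\cdot,z)\in W_0^{1,p}(\Omega_z)$. By \eqref{eq:mean_inf},
\begin{equation}\label{eq:slices}
\W(u,\Omega)\ge\mathfrak m_2|\Omega|+\int_\Omega\left(\langle(\nabla u)''\rangle^p-1\right)\diff x .
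\end{equation}
Conversely, let $\varphi$ be an $\R^2$-valued map in $W^{1,p}_0$ of the unit disc, and let $\rho(z)=1-|z|/\ell$. The map $\rho(z)\varphi(y/\rho(z))$ belongs to $W_0^{1,p}$ of the convex set $\{|y|<\rho(z)\}$. Its $y$-gradient is $\nabla\varphi(y/\rho)$, and its $z$-gradient is bounded by $\ell^{-1}(|\varphi|+|\nabla\varphi|)(y/\rho)$. Letting $\ell\to\infty$ we get $\mathfrak m(W,F_0)\le\mathfrak m_2$. By \eqref{eq:slices}, a minimizer $u$ would satisfy $\partial_d(u-u_0)=0$. Hence $u=u_0$, which contradicts \ref{L1}.
\end{proof}

\section{Proof of Theorem \ref{thm:elasticity}}\label{sect:elasticity}

\subsection{Incompatibility of a well}
In this subsection $E\subset\R^{3\times3}$ is a compact set with $SO(3)E=E$, and we assume that there is a two-dimensional subspace $\Pi\subset\R^3$ such that
\begin{equation}\label{eq:contraction}
|Fx|<|x|\qquad\mbox{for all }F\in E,\ x\in\Pi\setminus\{0\}.
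\end{equation}
Let $U\subset\R^3$ be open, let $v\in W^{1,2}(U)$, and let $G:U\to SO(3)\cup E$ be measurable. We put $\rho=|\nabla v-G|$ and, for balls $B$ with $4B\subset U$,
$$
\vartheta(B):=\frac{|B\cap\{G\in E\}|}{|B|},\qquad\varepsilon(B):=\left(\frac1{|B|}\int_{4B}\rho^2\diff x\right)^{1/2}.
$$
The following lemma is the key estimate. It says that the proportion of $E$ cannot be small and positive unless the error $\rho$ is present.

\begin{lem}\label{lem:key}
There is $C_0=C_0(E)\ge1$ such that $\vartheta(B)^{3/4}\le C_0\,(\vartheta(B)+\varepsilon(B))$.
\end{lem}
\begin{proof}
By scaling we may take $B=B_1$. We write $\vartheta,\varepsilon$ for short and assume $\varepsilon\le1$, as otherwise there is nothing to prove.\\

\noindent\underline{Step 1.} (An elliptic compatibility condition.) Let $\nu$ be a unit normal to $\Pi$ and let $\gamma>0$. For $X\in\R^{3\times3}$ we define a symmetric matrix $\mathcal LX$ by
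\begin{equation}\label{eq:defL}
\xi\cdot(\mathcal LX)\xi=(\xi\times\nu)\cdot X(\xi\times\nu)+\gamma\sum_{i=1}^3(\xi\times e_i)\cdot X(\xi\times e_i).
\end{equation}
The right-hand side vanishes for $X=a\otimes\xi$. So the operator $w\mapsto\dv\dv\mathcal L(\nabla w)$ has zero symbol, and
\begin{equation}\label{eq:saint_venant}
\int\mathcal L(I-\nabla v):\nabla^2\psi\diff x=0\qquad\mbox{for all }\psi\in C_c^2(B_4).
\end{equation}
We claim that, for small $\gamma$, there are $0<c_1\le c_2$ such that
\begin{equation}\label{eq:ellipticity}
c_1|I-F|^2\,I\le\mathcal L(I-F)\le c_2|I-F|^2\,I\qquad\mbox{for all }F\in SO(3)\cup E .
\end{equation}
Let $X=I-F$ and $|\xi|=1$. The sum in \eqref{eq:defL} equals $\tr X-\xi\cdot X\xi$, which is the trace of $X$ on $\xi^\perp$. If $F$ is the rotation by the angle $t$ about a unit vector $b$, then
$$
\sym X=(1-\cos t)(I-b\otimes b),\qquad|X|^2=4(1-\cos t).
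$$
So the first term in \eqref{eq:defL} lies in $[0,\frac14|X|^2]$ and the sum lies in $[\frac14|X|^2,\frac12|X|^2]$. This proves \eqref{eq:ellipticity} on $SO(3)$.

If $F\in E$, then \eqref{eq:contraction} and compactness give $x\cdot Xx\ge c|x|^2$ on $\Pi$. So the first term is at least $c|\xi\times\nu|^2$. The sum is bounded, and it is at least $c$ when $|\xi\times\nu|$ is small, uniformly in $F\in E$. For small $\gamma$ the form \eqref{eq:defL} is therefore uniformly positive. As $|X|$ is bounded from above and from below on $E$, \eqref{eq:ellipticity} follows.\\

\noindent\underline{Step 2.} (Rigidity.) By Theorem~\ref{thm:quoted}~\ref{Q:FJM}, there is $Q\in SO(3)$ with $\int_{B_1}|\nabla v-Q|^2\diff x\le C(\vartheta+\varepsilon^2)$. Replacing $v,G$ by $Q^Tv,Q^TG$, we may assume that $Q=I$. Then $w:=|I-G|^2$ satisfies
\begin{equation}\label{eq:w_small}
\int_{B_1}w\diff x\le C(\vartheta+\varepsilon).
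\end{equation}
Let $\mathcal M(S)=\min\{a:S\ :\ a=a^T,\ c_1I\le a\le c_2I\}$ be Pucci's minimal operator. By \eqref{eq:ellipticity} and \eqref{eq:saint_venant}, for all $\psi\in C_c^2(B_4)$,
\begin{equation}\label{eq:adjoint}
\int w\,\mathcal M(\nabla^2\psi)\diff x\le\int\mathcal L(\nabla v-G):\nabla^2\psi\diff x\le C\varepsilon\,\|\nabla^2\psi\|_2 .
\end{equation}

\noindent\underline{Step 3.} (Doubling.) For $\psi=(9-|x|^2)_+^k$ with $k\geq3$ we have
$$
\mathcal M(\nabla^2\psi)\ge2k\,(9-|x|^2)_+^{k-2}\left(2(k-1)c_1|x|^2-27c_2\right).
$$
For a fixed large $k$, this is nonnegative outside $B_1$ and uniformly positive on $B_2\setminus B_1$. So \eqref{eq:adjoint} and \eqref{eq:w_small} give
\begin{equation}\label{eq:doubling}
\int_{B_2}w\diff x\le C(\vartheta+\varepsilon).
\end{equation}

\noindent\underline{Step 4.} (Reverse H\"older inequality.) Let $g\in C_c^\infty(B_1)$, and let $\phi$ be the solution of $\mathcal M(\nabla^2\phi)=g$ from Theorem~\ref{thm:quoted}~\ref{Q:Pucci}. By Morrey's embedding, $\|\phi\|_{C^1(\overline{B_2})}\le C\|g\|_4$. Fix $\zeta\in C_c^\infty(B_2;[0,1])$ with $\zeta=1$ on $B_1$. Then $\psi=\zeta\phi$ satisfies $\|\nabla^2\psi\|_2\le C\|g\|_4$ and $\mathcal M(\nabla^2\psi)\ge g-C\|g\|_4$ in $B_2$. From \eqref{eq:adjoint} and \eqref{eq:doubling} we get
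$$
\int_{B_1}w\,g\diff x\le C(\vartheta+\varepsilon)\,\|g\|_4 .
$$
By duality, $\|w\|_{L^{4/3}(B_1)}\le C(\vartheta+\varepsilon)$. Since $w\ge c>0$ on $\{G\in E\}$, the lemma follows.
\end{proof}

Put $\vartheta_0=(2C_0)^{-4}$. A covering argument now gives a transition layer estimate in the spirit of Ball and James \cite{BJ}.

\begin{lem}\label{lem:layer}
Let $S\subset\{G\in SO(3)\}$ be measurable. Suppose that, for some $r>0$, every $x\in S$ satisfies $B_{4r}(x)\subset U$ and $\vartheta(B_r(x))>\vartheta_0$. Then
$$
|S|\le C(E)\int_{U\cap\{\rho>\vartheta_0/12\}}\rho^2\diff x .
$$
\end{lem}
\begin{proof}
For a.e.\ $x\in S$ we have $\vartheta(B_t(x))\to0$ as $t\to0$. So $x$ is the centre of a ball $B$ of radius less than $r$ with $\vartheta(B)=\vartheta_0$. Lemma~\ref{lem:key} gives $\varepsilon(B)\ge\vartheta_0$. The part of $4B$ where $\rho\le\vartheta_0/12$ contributes at most $\frac12\vartheta_0^2|B|$ to $\int_{4B}\rho^2\diff x$. Hence
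$$
\tfrac12\vartheta_0^2\,|B|\le\int_{4B\cap\{\rho>\vartheta_0/12\}}\rho^2\diff x .
$$
We conclude by applying the $5r$-covering lemma to the balls $4B$.
\end{proof}

\subsection{A staircase of wells}
Let $\Theta$ be the rotation $e_1\mapsto e_2\mapsto e_3\mapsto e_1$ and let $T=\diag(4,\frac12,1)$. There is a unit vector $\tau\perp e_3$ with $|T\tau|=1$. So there is $Q\in SO(3)$ such that $QT$ fixes $\tau$ and $e_3$. The matrix $N=QT-I$ satisfies
\begin{equation}\label{eq:N}
\operatorname{rank}N=1,\qquad Ne_3=0,\qquad e_2\cdot Ne_2\le|Te_2|-1=-\tfrac12 .
\end{equation}
For $j\in\Z$ let $T_j=\Theta^jT\Theta^{-j}$, and define $Q_j$ and $N_j$ in the same way. Define diagonal matrices $U_j$ by $U_0=I$ and $U_{j+1}=T_jU_j$. Then $U_{j+3}=2U_j$ and
$$
U_{-1}=\diag(2,1,\tfrac14),\qquad U_{-2}=\diag(2,\tfrac14,\tfrac12),\qquad U_{-3}=\tfrac12I .
$$
Consecutive wells $SO(3)U_j$ are rank-one connected. We destroy these connections by passing to
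$$
Z_j:=(I-\delta N_j)\,U_j,\qquad\delta>0 .
$$

\begin{lem}\label{lem:geometry}
For all small $\delta>0$ and all $j\in\Z$, the compact set
$$
E_j:=\{0\}\cup\bigcup_{i<j}SO(3)\,Z_iZ_j^{-1}
$$
satisfies \eqref{eq:contraction} for some plane. Moreover, $E_{j+3}=E_j$.
\end{lem}
\begin{proof}
We have $Z_{i+j}=\Theta^jZ_i\Theta^{-j}U_j$, so $E_j=E_0\Theta^{-j}$. It is therefore enough to prove that $|Z_ix|<|Z_0x|$ for all $i<0$ and all nonzero $x\in\operatorname{span}(e_2,e_3)$. For $i\le-2$ we have $|U_ix|\le\frac12|x|$, and the claim holds for small $\delta$, uniformly in $i$.

For $i=-1$, \eqref{eq:N} gives $Z_{-1}e_2=e_2$ and $|Z_0e_2|^2\ge1+\delta$. Consider the matrix of the quadratic form $|Z_0x|^2-|Z_{-1}x|^2$ in the basis $e_2,e_3$. Its first diagonal entry is at least $\delta$, the second is $\frac{15}{16}+O(\delta)$, and the off-diagonal entry is $O(\delta)$. So it is positive definite for small $\delta$.
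\end{proof}

We fix such a $\delta$ and put $L=2^{1/3}$ and $K=\{0\}\cup\bigcup_{j\in\Z}SO(3)Z_j$. The set $K$ is closed, $|Z_j|\le CL^j$ and $|Z_j^{-1}|\le CL^{-j}$.

\begin{lem}\label{lem:korn}
For all sufficiently large $q$ there is $C_q$ such that
$$
\int_{\R^3}|\nabla v|^q\diff x\le C_q\int_{\R^3}\dist(\nabla v,K)^q\diff x\qquad\mbox{for all }v\in C_c^\infty(\R^3).
$$
\end{lem}
\begin{proof}
Let $G(x)$ be a measurable choice of a point of $K$ nearest to $\nabla v(x)$. Put $\rho=|\nabla v-G|$ and $S_j=\{G\in SO(3)Z_j\}$. As $|G|\le2|\nabla v|$, the sets $S_j$ are bounded and $\Sigma:=\sum_jL^{jq}|S_j|$ is finite. Let $G_j=0$ on $\bigcup_{k>j}S_k$ and $G_j=G$ elsewhere, and put $\rho_j=|\nabla v-G_j|$.

We apply Lemma~\ref{lem:layer} with $E=E_j$ and $U=\R^3$ to the maps $v(Z_j^{-1}x)$ and $G_j(Z_j^{-1}x)Z_j^{-1}$ and to the set $Z_jS_j$. Its hypothesis holds for large $r$, because $S_j$ is bounded. There are only three different sets $E_j$, so
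$$
|S_j|\le CL^{-2j}\int_{\{\rho_j>\eta L^j\}}\rho_j^2\diff x,
$$
with $C$ and $\eta\in(0,1)$ depending only on $\delta$. On $S_k$ with $k>j$ we have $\rho_j\le\rho+CL^k$, and elsewhere $\rho_j=\rho$. Hence
$$
|S_j|\le CL^{-2j}\int_{\{\rho>\eta L^j\}}\rho^2\diff x+C\sum_{k>j}L^{2(k-j)}|S_k| .
$$
For $q>2$ we multiply by $L^{jq}$ and sum over $j\in\Z$. This yields
$$
\Sigma\le C(q)\int\rho^q\diff x+\frac{C}{L^{q-2}-1}\,\Sigma ,
$$
where the last constant $C$ does not depend on $q$. For large $q$ the last term can be absorbed. Since $\int|G|^q\diff x\le C(q)\Sigma$ and $|\nabla v|\le|G|+\rho$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elasticity}]
Let $\theta=\delta/(1+\delta)$ and let $r$ be the exponent from Assumption~\ref{ass:W0}. We choose $\delta$ so small that Lemma~\ref{lem:geometry} holds, $\det(I-\delta N)>0$ and $\theta L^r<1$. Define rotations $O_0=I$, $O_{j+1}=O_jQ_j$, and put $P_j=O_jU_j$, $A_j=O_jZ_j$. Then
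$$
P_{j+1}=P_j+O_jN_jU_j,\qquad A_j=P_j-\delta\,O_jN_jU_j ,
$$
so $(P_j,A_j)$ is a staircase with parameters $\theta$ and $L$. We have $\det P_j=2^j$ and $\det A_j=2^j\det(I-\delta N)$. The determinant is affine on rank-one segments, so $W_0$ is finite on each $[A_j,P_{j+1}]$. Moreover, $\sum_j\theta^jW_0(A_j)\le C\sum_j(\theta L^r)^j<\infty$.

Now take $q$ so large that Lemma~\ref{lem:korn} holds and $\theta L^q>1$. As $A_j\in K$, the frame-indifferent function
$$
f(F)=C_q\dist(F,K)^q-|F|^q
$$
satisfies Assumption~\ref{ass:abstract}. Let $V$ be given by Lemma~\ref{lem:envelope}, and fix a multiple $k$ of $3$ with $V(P_k)>0$. The staircase $(O_k^TP_{k+j},O_k^TA_{k+j})_{j\ge0}$ starts at $\lambda I$, where $\lambda=2^{k/3}$. After multiplying $V$ by a large constant, \eqref{eq:jensen_fails} holds for this staircase and $W=W_0+V$.

Finally, $u_0(x)=\lambda x$ minimizes $\W$ on $u_0+W_0^{1,q}(\Omega)$. For the term $W_0$ this follows from polyconvexity and $q>3$, and for $V$ from quasiconvexity and $q$-growth. Lemma~\ref{lem:realization} gives \ref{L1}--\ref{L3}.
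\end{proof}

\section{Extension to polyconvex integrands}\label{sect:poly}

\noindent In this section we prove Theorem~\ref{thm:poly}. Fix $\kappa\in(\frac3q,\frac3p)$ and put $\beta=1-\kappa\in(0,1)$. The staircase is now replaced by the radial map $U(x)=|x|^{-\kappa}x$, whose gradient at a unit vector $\omega$ is $I-\kappa\,\omega\otimes\omega$. For $n=3$ define
$$
g(S):=\int_0^\infty h(S/t)\,t^{q-1}\diff t .
$$
By \eqref{eq:h_bounds}, $q>3$ and Lemma~\ref{lem:sverak}, this function satisfies the assumptions of Lemma~\ref{lem:transfer}. It is positively $q$-homogeneous and
$$
g(I-\kappa\,\omega\otimes\omega)=\int_0^1(\beta-t)(1-t)^2\,t^{q-4}\diff t=\frac{2\,(3-q\kappa)}{q(q-1)(q-2)(q-3)}<0 .
$$
We fix $\varepsilon$ so small that $g_\varepsilon$ is still negative on these matrices.

Next, we add components to $U$ so that its gradients form the zero set of a polyconvex function. Let $\mathcal V$ be the $36$-dimensional space of functions $|x|^{\beta-7}\pi(x)$, where $\pi$ is a homogeneous polynomial of degree $7$ on $\R^3$. Let the components of $\mathbf U:\R^3\to\R^{36}$ be a basis of $\mathcal V$ beginning with $U^1,U^2,U^3$. We identify $F\in\R^{36\times3}$ with the linear map $\mathcal V\to\R^3$ that sends this basis to the rows of $F$. Thus $\nabla\mathbf U(\omega)$ is the map $w\mapsto\nabla w(\omega)$, and it is even in $\omega$. We write $F^\sharp$ for the upper $3\times3$ block of $F$. The $2\times2$ minors of $F$ form the bilinear map $M(F):(w,w')\mapsto Fw\times Fw'$. For $X\in\R^{3\times3}$, let $\sigma_2(X)=\frac12((\tr X)^2-\tr X^2)$ be the sum of its principal $2\times2$ minors.

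Let $\mathcal C_1$ and $\mathcal C_2$ be the convex cones generated by $\nabla\mathbf U(\omega)$ and by $M(\nabla\mathbf U(\omega))$ respectively, where $|\omega|=1$. They are closed, since $\tr F^\sharp=2+\beta$ and $\sigma_2(F^\sharp)=1+2\beta$ for $F=\nabla\mathbf U(\omega)$. The function
$$
H_0(F):=\dist(F,\mathcal C_1)^q+\dist(M(F),\mathcal C_2)^{q/2}
$$
is polyconvex and positively $q$-homogeneous.

\begin{lem}\label{lem:zero_set}
We have $H_0(F)=0$ if and only if $F=t\,\nabla\mathbf U(\omega)$ with $t\ge0$ and $|\omega|=1$.
\end{lem}
\begin{proof}
One implication is clear. Let $H_0(F)=0$ and $F\neq0$. Then $F^\sharp$ is positive definite, so $F$ is onto $\R^3$ and $M(F)\ne0$. Hence there are $c_1,\dots,c_k>0$ and pairwise nonparallel unit vectors $\omega_1,\dots,\omega_k$ such that
\begin{equation}\label{eq:minors}
Fw\times Fw'=\sum_{i=1}^kc_i\,\nabla w(\omega_i)\times\nabla w'(\omega_i)\qquad\mbox{for all }w,w'\in\mathcal V .
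\end{equation}

\noindent\underline{Step 1.} We show that $k\le4$. Let $\psi=|x|^{-6}\pi$ with $\pi$ a homogeneous polynomial of degree $6$. Then $\psi U^l\in\mathcal V$, and we let $X_\psi$ be the matrix with rows $F(\psi U^l)$, $l=1,2,3$. Since $\nabla\psi(\omega)\perp\omega$, the matrix
$$
\nabla(\psi U)(\omega)=\psi(\omega)(I-\kappa\,\omega\otimes\omega)+\omega\otimes\nabla\psi(\omega)
$$
has eigenvalues $\psi(\omega),\psi(\omega),\beta\psi(\omega)$. So \eqref{eq:minors} gives
\begin{equation}\label{eq:sigma2}
\sigma_2(X_\psi)=(1+2\beta)\sum_{i=1}^kc_i\,\psi(\omega_i)^2 .
\end{equation}
Suppose that $k\ge5$. Using products of linear forms, we find a five-dimensional space of functions $\psi$ on which evaluation at $\omega_1,\dots,\omega_5$ is injective. Symmetric traceless matrices have codimension $4$, so $X_\psi$ is such a matrix for some $\psi\ne0$ in this space. Then $\sigma_2(X_\psi)\le0$, contrary to \eqref{eq:sigma2}.\\

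\noindent\underline{Step 2.} We show that $w\mapsto(\nabla w(\omega_i))_{i\le k}$ maps $\mathcal V$ onto $(\R^3)^k$. Fix $i$. By Step~1, there is a cubic form $\pi$ that vanishes at $\omega_j$ exactly when $j\ne i$. For a linear form $\ell$, the function $w=|x|^{\beta-7}\ell\,\pi^2$ has zero gradient at $\omega_j$ for $j\neq i$. If also $\nabla w(\omega_i)=0$, then Euler's identity gives $\ell(\omega_i)=0$, and then $\nabla\ell=0$. So the map $\ell\mapsto\nabla w(\omega_i)$ is injective, and hence onto $\R^3$.\\

\noindent\underline{Step 3.} If $\nabla w(\omega_i)=0$ for all $i$, then $Fw=0$, by \eqref{eq:minors} and because $F$ is onto. Thus $Fw=\sum_iY_i\nabla w(\omega_i)$ for some $Y_i\in\R^{3\times3}$. By Step~2 and \eqref{eq:minors},
$$
Y_i\xi\times Y_j\xi'=\delta_{ij}\,c_i\,\xi\times\xi'\qquad\mbox{for all }\xi,\xi'\in\R^3 .
$$
For $i=j$ this means $\cof Y_i=c_iI$, so $Y_i=\pm\sqrt{c_i}\,I$. The identity for $i\ne j$ is then impossible, so $k=1$. The sign is positive because $F^\sharp$ is positive definite.
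\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
By Lemma~\ref{lem:zero_set}, $g_\varepsilon(F^\sharp)<0$ whenever $H_0(F)=0$ and $F\ne0$. Homogeneity and compactness give $g_\varepsilon(F^\sharp)\le CH_0(F)-c|F|^q$ with $c>0$. Since $g_\varepsilon$ satisfies \ref{A2}, we obtain by density
\begin{equation}\label{eq:korn_poly}
\int_{\R^3}|\nabla v|^q\diff x\le C\int_{\R^3}H_0(\nabla v)\diff x
\end{equation}
for all compactly supported $v\in W^{1,q}(\R^3)$.

Let $u_0$ be smooth and equal to $\mathbf U$ near $\partial B_1$, and let $u\in u_0+W^{1,q}_0(B_1)$. Extend $u$ by $\mathbf U$ outside $B_1$ and apply \eqref{eq:korn_poly} to $\zeta(x/R)\,u(x)$, where $\zeta\in C_c^\infty(B_2)$ equals $1$ on $B_1$. We have $H_0(\nabla\mathbf U)=0$, and the annulus $B_{2R}\setminus B_R$ contributes $O(R^{3-q\kappa})$ to the right-hand side. Letting $R\to\infty$ we get
$$
C\int_{B_1}H_0(\nabla u)\diff x\ge\int_{\R^3\setminus B_1}|\nabla\mathbf U|^q\diff x>0 .
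$$
This bound does not depend on $u$. On the other hand, $\mathbf U\in u_0+W_0^{1,p}(B_1)$ because $p\kappa<3$. For $H=\Lambda H_0$, the energy of $\mathbf U$ equals $\int_{B_1}|\nabla\mathbf U|^p\diff x$ regardless of $\Lambda$. So \eqref{eq:gap} holds for large $\Lambda$.
\end{proof}

\appendix
\section{Supplementary material}

\subsection{Quoted results}

\begin{thm}\label{thm:quoted}
The following statements hold.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q:envelope} {\rm(\cite[Chapters 5 and 6]{Dacorogna})} If $f:\R^{n\times n}\to\R$ is continuous and bounded from below, then its quasiconvex envelope
$$
F\mapsto\inf_{\varphi\in C_c^\infty(B_1)}\frac1{|B_1|}\int_{B_1}f(F+\nabla\varphi)\diff x
$$
is continuous, quasiconvex and rank-one convex.
\item\label{Q:NV} {\rm(\cite{NV})} If $1<q\le2$ and $\phi\in C_c^\infty(\R^2)$, then $(q-1)\|\partial_1^2\phi-\partial_2^2\phi\|_q\le\|\Delta\phi\|_q$.
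\item\label{Q:FJM} {\rm(\cite[Theorem 3.1]{FJM})} If $\Omega\subset\R^3$ is a bounded Lipschitz domain and $v\in W^{1,2}(\Omega)$, then there is $Q\in SO(3)$ with $\|\nabla v-Q\|_2\le C(\Omega)\|\dist(\nabla v,SO(3))\|_2$.
\item\label{Q:Pucci} {\rm(\cite[Chapter 17]{GT}, \cite[Chapters 3 and 7]{CC})} Let $\mathcal M$ be Pucci's minimal operator in $\R^3$ with ellipticity constants $c_1,c_2$, and let $g\in C_c^\infty(B_1)$. The problem $\mathcal M(\nabla^2\phi)=g$ in $B_3$, $\phi=0$ on $\partial B_3$, has a solution $\phi\in C^2(B_3)\cap C(\overline{B_3})$, and $\|\phi\|_{W^{2,4}(B_2)}\le C(c_1,c_2)\|g\|_4$.
\end{enumerate}
\end{thm}

\noindent The estimate in \ref{Q:Pucci} combines the Alexandrov--Bakelman--Pucci inequality with Caffarelli's interior $W^{2,4}$ estimate for concave equations.

\subsection{Proof of Theorem \ref{thm:wells}}
\begin{proof}
If the wells coincide, we apply \ref{Q:FJM}. Otherwise the middle singular value of $A'A^{-1}$ is different from $1$. Indeed, if it were $1$, then $A'A^{-1}$ would agree with a rotation on some plane, and this gives a rank-one connection. After exchanging the wells if necessary and changing variables, we may assume that $A=I$ and that $A'$ has two singular values less than $1$. Then $E=SO(3)A'$ satisfies \eqref{eq:contraction}.

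Let $G_k$ be a measurable choice of a point of $K$ nearest to $\nabla u_k$, and let $\chi_k$ be the indicator function of $\{G_k\in E\}$. Along a subsequence, $\chi_k\to\chi$ weakly-$*$ in $L^\infty(\Omega)$. By Lemma~\ref{lem:key}, the mean $\vartheta$ of $\chi$ over any ball $B$ with $4B\subset\Omega$ satisfies $\vartheta^{3/4}\le C_0\vartheta$. So $\vartheta=0$ or $\vartheta\ge16\vartheta_0$. The family of such balls is connected and $\vartheta$ is continuous on it, so the same alternative holds for all of them.

In the first case $\chi_k\to0$ in $L^1(\Omega)$. In the second case, fix $\Omega'\Subset\Omega$ and a small $r>0$. The means of $\chi_k$ over $B_r(x)$ converge uniformly for $x\in\Omega'$, so they exceed $\vartheta_0$ for large $k$. Lemma~\ref{lem:layer} gives $|\Omega'\cap\{\chi_k=0\}|\to0$, and therefore $\chi_k\to1$ in $L^1(\Omega)$. In both cases the distance from $\nabla u_k$ to a single well tends to $0$ in $L^2(\Omega)$, and \ref{Q:FJM} finishes the proof.
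\end{proof}

\end{document}
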